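\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Example}[Proposition]{Example}

\begin{document}

\title[Essential dimension of genus one curves]%
{The essential dimension of genus one curves of degree $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

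\begin{abstract}
Let $C$ be a genus one curve with a rational divisor of degree $n\geq 3$.
We ask how many independent parameters are needed to define $C$. Over any
base field, we show that the answer in the worst case is $n$ if $n$ is a
prime power, and $n/2+1$ if $n$ is twice an odd prime power. For other $n$
we give upper and lower bounds.

We also treat curves with a prescribed Jacobian. For example, let $E/\Q$
be an elliptic curve with a prime of reduction type $\mathrm{I}_1$. Then
for every prime power $n$, the genus one curves of degree $n$ with Jacobian
$E$ require exactly $n-1$ parameters.
\end{abstract}

\maketitle

\renewcommand{\theenumi}{\roman{enumi}}

\section{Introduction}
\label{S:intro}

Let $k$ be a field, and let $C$ be a genus one curve over an extension $K$
of $k$. We say that $C$ \emph{has degree $n$} if it carries a $K$-rational
divisor of degree $n$. For $n\geq 3$ this gives a model for $C$ in
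$\PP^{n-1}$: a plane cubic if $n=3$, an intersection of two quadrics if
$n=4$, and so on. We say that $C$ \emph{descends} to an intermediate field
$k\subset K_0\subset K$ if it is isomorphic to the base change of a curve
over $K_0$. The least transcendence degree over $k$ of such a field is the
\emph{essential dimension} $\ed_k(C)$. This way of counting parameters goes
back to Buhler and Reichstein \cite{BuR}.

Over an algebraically closed field the $j$-invariant is the only parameter.
Over other fields the situation is quite different. Using Tate curves,
Brosnan, Reichstein and Vistoli \cite{BRV} showed that $\ed_k(C)$ is
unbounded as $C$ runs over all genus one curves. This leaves the problem of
computing
\[ e_k(n)=\max\{\ed_k(C) : C \text{ is a genus one curve of degree } n\}, \]
where the maximum is also taken over all $K$. Berhuy and Favi \cite{BF}
showed that plane cubics need three parameters, in characteristic other
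than $2$ and $3$. As far as we know, no value with $n\geq 4$ has been
determined.

Throughout we write $n=n_1\cdots n_s$, where $n_1>\cdots>n_s>1$ are powers
of distinct primes, and we put
\[ c(n)=\sum_{i=1}^s (n_i-1). \]

\begin{Theorem}
\label{T:main}
Let $k$ be any field and let $n\geq 3$.
\begin{enumerate}
\item If $n$ is a prime power then $e_k(n)=n$.
\item Otherwise $n_1+1\leq e_k(n)\leq c(n)+1$. In particular, if $n$ is
twice an odd prime power then $e_k(n)=n/2+1$.
\end{enumerate}
\end{Theorem}

The characteristic of $k$ is allowed to divide $n$. We do not determine
$e_k(n)$ for the remaining values of $n$, the smallest of which is $12$.
We explain in Remark~\ref{R:CKM} why a conjecture of Colliot-Th\'el\`ene,
Karpenko and Merkurjev \cite{CKM} would imply that the upper bound is
always attained.

In descent calculations the Jacobian is usually given in advance. For an
elliptic curve $E/k$ we therefore write $e_k(E,n)$ for the maximum of
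$\ed_k(C)$ over the curves of degree $n$ with Jacobian $E\times_k K$. If
$k$ is a number field, then a theorem of Brosnan and Sreekantan \cite{BS}
shows that torsors under $E$ can require arbitrarily many parameters. Under
a condition on the reduction of $E$ we obtain exact values.

\begin{Theorem}
\label{T:fixed}
Let $E$ be an elliptic curve over a field $k$, and let $n\geq 2$. Suppose
that $E$ has multiplicative reduction at a discrete valuation $v$ of $k$,
and that $v(j(E))$ is coprime to $n$.
\begin{enumerate}
\item If $n$ is a prime power then $e_k(E,n)=n-1$.
\item Otherwise $n_1\leq e_k(E,n)\leq c(n)$. In particular, if $n$ is
twice an odd prime power then $e_k(E,n)=n/2$.
\end{enumerate}
\end{Theorem}

Our lower bounds rest on Karpenko's theorem \cite{Ka} that the
Severi--Brauer variety of a division algebra of prime power degree cannot
be compressed. Its use in bounding essential dimensions is due to Brosnan,
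Reichstein and Vistoli \cite{BRV}, Florence \cite{Fl}, and Karpenko and
Merkurjev \cite{KM}. In particular, the idea of twisting an equivariant map
to obtain a self-map of a Severi--Brauer variety can be found in \cite{Fl}.

These methods are well suited to a curve \emph{together with} its embedding
in $\PP^{n-1}$. The difficulty is that a field of definition for $C$ need
not carry the embedding, and forgetting it can reduce the number of
parameters drastically; see Example~\ref{E:37}. We get round this by
constructing a torsor under a Tate curve for which every field of
definition, after completion and a finite extension, must solve a norm
equation. Reducing a solution modulo the maximal ideal gives a rational
self-map of $\PP^{n-1}$ that commutes with the action of
$\Z/n\Z\times\mu_n$. The dimension of its image is bounded by the
transcendence degree of the field.

\subsection{Outline of the article}

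Section~\ref{S:prelim} fixes notation and recalls the description of
torsors under a Tate curve. In Section~\ref{S:upper} we prove the upper
bounds, by equipping $C$ with a divisor that has no symmetries.

In Section~\ref{S:heis} we study the action of $\Z/n\Z\times\mu_n$ on
$\PP^{n-1}$, and show that an equivariant self-map has large image.
Section~\ref{S:tate} constructs such a map from a field of definition, and
completes the proofs of Theorems~\ref{T:main} and~\ref{T:fixed}. It also
computes the essential dimension at a prime. We end with some examples in
Section~\ref{S:examples}.

\section{Preliminaries}
\label{S:prelim}

\subsection{Notation}

Curves are smooth, projective and geometrically connected. We write
$K^\sep$ and $\overline K$ for a separable and an algebraic closure of $K$.
By the image of a rational map we mean the closure of the image of its
domain of definition.

For a prime $p$, we write $\ed_k(C;p)$ for the minimum of
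$\ed_k(C\times_K K')$ over all finite extensions $K'/K$ of degree coprime
to $p$. Using this in place of $\ed_k(C)$ defines numbers $e_k(n;p)$ and
$e_k(E,n;p)$.

\subsection{Primary components}

A genus one curve $C/K$ is a torsor under its Jacobian $E$, and so has a
class $[C]\in H^1(K,E)$. The class $m[C]$ is represented by $\Pic^m(C)$,
and for $m\geq 1$ the map $P\mapsto [mP]$ is a morphism $C\to\Pic^m(C)$ of
degree $m^2$.

\begin{Lemma}
\label{L:primary}
If $C$ has degree $n$ then $[C]=[C_1]+\cdots+[C_s]$, where $C_i$ is a
torsor under $E$ of degree $n_i$.
\end{Lemma}

\begin{proof}
Since $\Pic^n(C)$ has a rational point, $n[C]=0$. Let $[C_i]$ be the
primary component of $[C]$ that is killed by $n_i$. It is a positive
multiple of $[C]$, so there is a finite morphism $C\to C_i$. Pushing
forward shows that $C_i$ has a divisor of degree $n$. Pulling back the
origin along $C_i\to\Pic^{n_i}(C_i)\cong E$ gives a divisor of degree
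$n_i^2$. It remains to note that $\gcd(n,n_i^2)=n_i$.
\end{proof}

\subsection{Torsors under a Tate curve}

Let $K$ be complete with respect to a discrete valuation $v$, and let $E/K$
have split multiplicative reduction. By Tate's theory \cite{Ta} there is a
period $q\in K^\times$, with $v(q)=-v(j(E))$, and an exact sequence of
Galois modules
\[ 0\longrightarrow\Z\xrightarrow{\;1\mapsto q\;}(K^\sep)^\times
\longrightarrow E(K^\sep)\longrightarrow 0. \]
For a character $\chi\in H^1(K,\Q/\Z)$ we write $K_\chi$ for the cyclic
extension it cuts out. The following description is well known.

\begin{Lemma}
\label{L:tate}
There is an isomorphism
\[ H^1(K,E)\cong\{\chi\in H^1(K,\Q/\Z) :
q \text{ is a norm from } K_\chi\}, \]
compatible with extensions of complete discretely valued fields. If $\chi$
has order $n$, then the corresponding torsor has degree $n$.
\end{Lemma}

\begin{proof}
By Hilbert's Theorem 90, $H^1(K,E)$ is the kernel of the map
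$H^1(K,\Q/\Z)=H^2(K,\Z)\to\Br(K)$. This map sends $\chi$ to the class of
the cyclic algebra $(\chi,q)$, which vanishes if and only if $q$ is a norm
from $K_\chi$; see \cite[Chapter XIV, \S1]{Se}. The torsor corresponding to
$\chi$ becomes trivial over $K_\chi$, and this gives the last statement.
\end{proof}

\section{Descending curves of degree $n$}
\label{S:upper}

A curve over a finite field has essential dimension $0$. We may therefore
assume in this section that $K$ is infinite.

\begin{Lemma}
\label{L:rigid}
Let $C/K$ have degree $n\geq 2$. Then there is a geometrically reduced
effective divisor $D$ on $C$, of degree $n$, that is not preserved by
translation by any non-zero point of $E(\overline K)$. If $n\geq 3$ then we
may arrange that $D$ is not preserved by any non-trivial automorphism of
$C\times_K\overline K$.
\end{Lemma}

\begin{proof}
Let $|D_0|\cong\PP^{n-1}_K$ be a complete linear system of degree $n$.
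Since $K$ is infinite, it suffices to show that a general member has the
required properties.

If $n\geq 3$ then $D_0$ is very ample, so a general member is geometrically
reduced by Bertini's theorem. The automorphisms preserving the class of
$D_0$ form a finite group, and this group acts faithfully on $|D_0|$. A
general member therefore has trivial stabiliser.

If $n=2$ then the map $C\to\PP^1$ is separable, since $C$ has genus one. So
again a general member is geometrically reduced. If it is preserved by
translation by $T\neq0$, then $2T=0$ and it takes the form $(P)+(P+T)$. For
each $T$, only finitely many divisors of this form belong to $|D_0|$.
\end{proof}

\begin{Proposition}
\label{P:upper-fixed}
Let $E/k$ be an elliptic curve, and let $C/K$ be a torsor under $E$ of
degree $n\geq 2$. Then $C$ descends, as a torsor, to a field of
transcendence degree at most $n-1$ over $k$.
\end{Proposition}

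\begin{proof}
Let $E^n/E\cong E^{n-1}$ be the quotient of $E^n$ by simultaneous
translation. Let $U\subset E^n/E$ be the open subset where the $n$ points
are distinct and the symmetric group $S_n$ acts freely, and let
$\widetilde U\subset E^n$ be its inverse image. Then
\[ \widetilde U/S_n\longrightarrow U/S_n \]
is a torsor under $E$, over a $k$-variety of dimension $n-1$.

Take $D$ as in Lemma~\ref{L:rigid}. An isomorphism of torsors
$\varphi\colon C\to E$ over $K^\sep$ gives a point $\varphi(D)$ of
$\widetilde U/S_n$. Its image $u$ in $U/S_n$ does not depend on $\varphi$,
and is therefore defined over $K$. The fibre above $u$ is the torsor of all
such isomorphisms $\varphi$, which has class $-[C]$. Hence $[C]$ descends
to the residue field of $u$.
\end{proof}

\begin{Proposition}
\label{P:upper}
If $C$ has degree $n\geq 3$ then $\ed_k(C)\leq n$.
\end{Proposition}

\begin{proof}
Pairs consisting of a genus one curve and an \'etale divisor of degree $n$
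are classified by $[\mathcal M_{1,n}/S_n]$. This is a separated
Deligne--Mumford stack of finite type and dimension $n$ over $k$; see
\cite{Kn}. The pairs with no non-trivial automorphisms form an open
substack that is an algebraic space. By Lemma~\ref{L:rigid} this space has
a $K$-point of the form $(C,D)$. The pair descends to the residue field of
that point, which has transcendence degree at most $n$.
\end{proof}

\begin{Corollary}
\label{C:upper}
We have $e_k(E,n)\leq c(n)$ for all $E/k$ and $n\geq2$, and
$e_k(n)\leq c(n)+1$ for all $n\geq 3$.
\end{Corollary}

\begin{proof}
Write $[C]=\sum[C_i]$ as in Lemma~\ref{L:primary}. For the first statement
we apply Proposition~\ref{P:upper-fixed} to each $C_i$, and take the
compositum of the resulting fields.

If $n\geq 3$ then $n_1\geq 3$. By Proposition~\ref{P:upper} the curve $C_1$
descends to a field $k_1$ of transcendence degree at most $n_1$. So do its
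Jacobian and its structure as a torsor. We now apply
Proposition~\ref{P:upper-fixed} to $C_2,\ldots,C_s$, with $k_1$ as the base
field.
\end{proof}

\section{Equivariant maps and their twists}
\label{S:heis}

Let $\F$ be any field. We give $\PP^{n-1}$ coordinates $x_i$ indexed by
$\Z/n\Z$, and let the group scheme $G_n=\Z/n\Z\times\mu_n$ act by
\[ \sigma\colon x_i\mapsto x_{i+1}, \qquad
\zeta\colon x_i\mapsto\zeta^i x_i. \]
Stability and equivariance under $G_n$ are meant scheme-theoretically, and
torsors under $G_n$ are taken in the flat topology.

\subsection{Severi--Brauer varieties}

Let $\tau$ be a $G_n$-torsor over a field $F\supset\F$. Twisting
$\PP^{n-1}$ by $\tau$ gives a Severi--Brauer variety over $F$. By flat
descent we may also twist stable closed subschemes and equivariant rational
maps. Since $\tau$ becomes trivial over $\overline F$, this does not change
dimensions or degrees.

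\begin{Lemma}
\label{L:division}
There is a field $F\supset\F$ and a $G_n$-torsor $\tau$ over $F$ such that
the twist of $\PP^{n-1}$ by $\tau$ is the Severi--Brauer variety of a
division algebra of degree $n$.
\end{Lemma}

\begin{proof}
The algebra of $n\times n$ matrices is generated by the diagonal matrices
and a cyclic permutation matrix $S$. Acting by conjugation, $\sigma$
permutes the diagonal entries cyclically and fixes $S$, whereas $\zeta$
fixes the diagonal matrices and multiplies $S$ by $\zeta^{\pm1}$.

Choose a cyclic extension $M/\kappa$ of degree $n$ with $\kappa\supset\F$.
Let $F=\kappa(u)$, where $u$ is an indeterminate, and let
$\tau=\Spec M(u^{1/n})$. The twisted algebra is generated by $M(u)$ and an
element $S$, inducing a generator of $\Gal(M(u)/F)$, with $S^n=u^{\pm1}$.
The $u$-adic valuation of a norm from $M(u)$ is divisible by $n$. This
cyclic algebra therefore has order $n$ in $\Br(F)$, and so is a division
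algebra.
\end{proof}

We use the following result of Karpenko, which holds in every
characteristic. See \cite[Theorem 2.1]{Ka}, and also
\cite[Section 11]{BR}.

\begin{Theorem}
\label{T:karpenko}
Let $X$ be the Severi--Brauer variety of a central division algebra whose
degree is a power of a prime $p$. Let $Z\subset X\times X$ be an integral
closed subscheme. If the first projection $Z\to X$ is dominant and
generically finite of degree coprime to $p$, then the second projection is
dominant. In particular, every rational map $X\dashrightarrow X$ is
dominant.
\end{Theorem}

\begin{Proposition}
\label{P:primepower}
Let $n$ be a power of $p$, and let $Z\subset\PP^{n-1}\times\PP^{n-1}$ be a
$G_n$-stable integral closed subscheme. If the first projection is dominant
and generically finite of degree coprime to $p$, then the second projection
is dominant.
\end{Proposition}

\begin{proof}
We twist by the torsor in Lemma~\ref{L:division} to obtain
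$Z'\subset X\times X$. The generic fibre of the first projection
$Z'\to X$ is finite of degree coprime to $p$, and so contains a point of
degree coprime to $p$. We apply Theorem~\ref{T:karpenko} to the closure of
this point.
\end{proof}

\subsection{Composite degree}

When $n$ has a second prime factor we can gain one more dimension. The
argument is an instance of the fixed point method of Reichstein and
Youssin, and of Koll\'ar and Szab\'o \cite{RY}.

\begin{Proposition}
\label{P:composite}
Suppose that $n$ is not a prime power. Then the image of any
$G_n$-equivariant rational map
$f\colon\PP^{n-1}\dashrightarrow\PP^{n-1}$ has dimension at least $n_1$.
\end{Proposition}

\begin{proof}
Let $Y$ be the image of $f$, and put $m=n/n_1>1$. The fixed scheme of
$\mu_m\subset G_n$ is the disjoint union of the $m$ linear subspaces
\[ \Lambda_a=\{x_i=0 \text{ for all } i\not\equiv a \bmod m\}
\cong\PP^{n_1-1}. \]
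Each is stable under $H=(m\Z/n\Z)\times\mu_{n_1}$. Since $m$ and $n_1$ are
coprime, there is an isomorphism $H\cong G_{n_1}$ under which the action on
$\Lambda_a$ is the standard one.

Let $\langle i\rangle\in\{0,\ldots,m-1\}$ be the residue of $i$ mod $m$,
and consider the dominant rational map
\[ \Phi\colon\PP^{n-1}\times\A^1\dashrightarrow\PP^{n-1};\qquad
((x_i),\lambda)\mapsto(\lambda^{\langle i\rangle}x_i). \]
It is equivariant for $H\times\mu_m$, where on the left $H$ acts on the
first factor and $\mu_m$ acts by scaling $\lambda$. Since $Y$ is
projective, $f\circ\Phi$ is defined at the generic point of the divisor
$\lambda=0$. Restricting to this divisor gives an $H$-equivariant rational
map $g\colon\PP^{n-1}\dashrightarrow Y$. Its image $W$ is fixed pointwise
by $\mu_m$, and so is contained in some $\Lambda_a$.

We claim that $W=\Lambda_a$. By Lemma~\ref{L:division} there is an
$H$-torsor, over some field $F$, that twists $\Lambda_a$ to the
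Severi--Brauer variety $X$ of a division algebra of degree $n_1$. Let $P'$
and $W'$ be the corresponding twists of $\PP^{n-1}$ and $W$. Then $P'$ is
smooth and contains $X$, so it has a point over the function field $F(X)$.
The twist of $g$ is a rational map from $P'$ to the projective variety
$W'$. By the Lang--Nishimura lemma \cite[Proposition A.6]{RY}, $W'$ also
has a point over $F(X)$. This point is a rational map
$X\dashrightarrow W'\subset X$, and Theorem~\ref{T:karpenko} shows that
$W'=X$. This proves the claim.

Thus $\Lambda_a\subset Y$. The inclusion is strict, since $Y$ is stable
under $\sigma$ and $\Lambda_a$ is not. As $Y$ is irreducible, it follows
that $\dim Y\geq n_1$.
\end{proof}

\section{Fields of definition and norm equations}
\label{S:tate}

\subsection{Construction of the torsor}
\label{S:construction}

Let $k$, $v$, $E$ and $n$ be as in Theorem~\ref{T:fixed}. Let
$\widetilde k$ be the completion of $k$, or an unramified quadratic
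extension of it, over which the reduction of $E$ is split. We write $\F$
for its residue field and $q\in\widetilde k$ for the Tate period. By
hypothesis $v(q)$ is coprime to $n$.

Let $y_1,\ldots,y_{n-1}$ be indeterminates, and put
\[ y_0=1-y_1-\cdots-y_{n-1},\qquad b=y_0y_1\cdots y_{n-1}. \]
Let $N_0$ be the completion of $\widetilde k(y_1,\ldots,y_{n-1})$ with
respect to the Gauss valuation. Since $b$ is a unit, the extension
\[ N=N_0(t),\qquad t^n=q/b, \]
is totally ramified of degree $n$. So $N$ is a complete discretely valued
field with residue field $M=\F(y_1,\ldots,y_{n-1})$. We keep the names
$y_i$ and $b$ for the residues of these elements.

Let $\sigma$ be the automorphism of $N$ that fixes $\widetilde k$ and $t$,
and sends $y_i$ to $y_{i+1}$. Put $K=N^\sigma$. As $\sigma$ has order $n$
on $M$, the extension $N/K$ is unramified and cyclic of degree $n$, and $K$
has residue field $\kappa=M^\sigma$. Let $\chi$ be the character of
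$\Gal(N/K)$ with $\chi(\sigma)=1/n$. The norm of $ty_0$ is $t^nb=q$.
Therefore $\chi$ corresponds under Lemma~\ref{L:tate} to a torsor $C/K$
under $E$, of degree $n$.

The residue fields are related to the action in Section~\ref{S:heis} as
follows. The functions $r_i=x_{i+1}/x_i$ identify the complement of the
coordinate hyperplanes in $\PP^{n-1}_\F$ with the torus
\[ T=\{r_0r_1\cdots r_{n-1}=1\}. \]
The action of $G_n$ on $T$ is given by $r_i\mapsto r_{i+1}$ and
$r_i\mapsto\zeta r_i$. Putting $\beta=1/\sum r_i$ and $y_i=\beta r_i$
identifies the function field $L=\F(T)$ with $M(\beta)$, where $\beta^n=b$.
The polynomial $X^n-b$ is Eisenstein at $y_0$, so $[L:M]=n$. Moreover
$\sigma$ fixes $\beta$, while $\zeta\in\mu_n$ fixes $M$ and sends $\beta$
to $\zeta^{-1}\beta$.

\subsection{The equivariant map attached to a field of definition}

\begin{Proposition}
\label{P:key}
Let $K'/K$ be a finite extension of degree coprime to $n$. Suppose that
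$C\times_KK'$ descends, as a curve, to a field $k\subset K_0\subset K'$ of
transcendence degree $d$ over $k$. Then there is a $G_n$-stable integral
closed subscheme $Z\subset\PP^{n-1}_\F\times\PP^{n-1}_\F$ such that
\begin{enumerate}
\item the first projection is dominant and generically finite of degree
dividing $[K':K]$, and
\item the image of the second projection has dimension at most $d$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The field $K'$ is complete and discretely valued. If $\kappa'$ is its
residue field then $[\kappa':\kappa]$ divides $[K':K]$. Since this degree
is coprime to $n$, the algebras
\[ N'=N\otimes_KK',\qquad M'=M\otimes_\kappa\kappa',\qquad
L'=L\otimes_\kappa\kappa'=M'(\beta) \]
are fields. The extension $N'/K'$ is unramified, and $N'$ has residue field
$M'$.

We first descend the character $\chi$. Let $C_0/K_0$ be a model for
$C\times_KK'$, and let $K_1$ be the topological closure of $K_0$ in $K'$.
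The valuation is non-trivial on $k$, so $K_1$ is a complete discretely
valued field. We enlarge it by three finite extensions inside $K'$. The
first ensures that $\widetilde k\subset K_1$. For the second we note that
the scheme of isomorphisms between two elliptic curves is finite. We may
therefore assume that the identification of the Jacobian of $C_0$ with $E$
is defined over $K_1$. Then $C_0$ has a class in $H^1(K_1,E)$ that
restricts to the class of $C\times_KK'$. Let $\chi_1$ be the corresponding
character. Since $n\chi_1$ vanishes over $K'$, the field it cuts out lies
in $K'$, and we take this as our third extension.

Now $\chi_1$ has order $n$, and its restriction to $K'$ agrees with that of
$\chi$. It therefore cuts out a subfield $N_1\subset N'$ such that $\sigma$
restricts to a generator of $\Gal(N_1/K_1)$. By Lemma~\ref{L:tate} there
exists $z\in N_1$ with
\begin{equation}
\label{E:norm}
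\prod_{i=0}^{n-1}\sigma^i(z)=q.
\end{equation}
Let $M_1\subset M'$ be the residue field of $N_1$. Elements of $K_0$ whose
residues are algebraically independent over the residue field of $k$ are
algebraically independent over $k$. Completion does not change the residue
field, and a finite extension changes it by a finite extension. Hence
\begin{equation}
\label{E:trdeg}
\trdeg_\F M_1\leq d.
\end{equation}

The conjugates of $z$ all have the same valuation. Comparing
\eqref{E:norm} with $t^nb=q$ shows that $z/t$ is a unit in $N'$. Let
$w\in M'$ be its residue, so that $\prod\sigma^i(w)=b$. We put
\[ r_i'=\sigma^i(w)/\beta\in L'. \]
These elements have product $1$. They are permuted cyclically by $\sigma$,
and are multiplied by $\zeta$ under the action of $\mu_n$. In other words,
\[ (r,r')\colon\Spec L'\longrightarrow T\times T
\subset\PP^{n-1}_\F\times\PP^{n-1}_\F \]
is $G_n$-equivariant. Let $Z$ be its scheme-theoretic image. This is
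integral, and it is $G_n$-stable since $G_n$ is flat over $\F$. Its
function field lies between $L$ and $L'$, which proves (i).

The image of the second projection has function field
$\F(r_0',\ldots,r_{n-1}')$. The relation $\prod r_i'=1$ shows that this is
algebraic over the field generated by the ratios $r_i'/r_0'$. But
$r_i'/r_0'$ is the residue of the unit $\sigma^i(z)/z\in N_1$, and so
belongs to $M_1$. Thus (ii) follows from \eqref{E:trdeg}.
\end{proof}

\begin{Corollary}
\label{C:lower}
Let $C$ be the curve constructed in Section~\ref{S:construction}.
\begin{enumerate}
\item If $n$ is a power of $p$ then $\ed_k(C)\geq\ed_k(C;p)\geq n-1$.
\item If $n$ is not a prime power then $\ed_k(C)\geq n_1$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (i) we combine Propositions~\ref{P:key} and~\ref{P:primepower}. For
(ii) we take $K'=K$ in Proposition~\ref{P:key}. Then $Z$ is the closure of
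the graph of an equivariant rational map, and
Proposition~\ref{P:composite} applies.
\end{proof}

\subsection{Proofs of the main theorems}

Theorem~\ref{T:fixed} follows from Corollaries~\ref{C:upper}
and~\ref{C:lower}.

\begin{proof}[Proof of Theorem~\ref{T:main}]
The upper bounds are in Corollary~\ref{C:upper}. For the lower bounds, let
$j$ be an indeterminate, and let $E/k(j)$ be the elliptic curve
\begin{equation}
\label{E:generic}
y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac{1}{j-1728}.
\end{equation}
In every characteristic this has $j$-invariant $j$, and it has
multiplicative reduction at the place $j=\infty$, where $v(j)=-1$. Let $C$
be the curve of degree $n$ constructed from $E/k(j)$ in
Section~\ref{S:construction}. Any field to which $C$ descends contains the
$j$-invariant of its Jacobian. Hence
\begin{equation}
\label{E:plusone}
\ed_k(C)=\ed_{k(j)}(C)+1,
\end{equation}
and we conclude by Corollary~\ref{C:lower}.
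\end{proof}

When we work at a single prime there is no gap between the bounds.

\begin{Theorem}
\label{T:local}
Let $p^r>1$ be the exact power of a prime $p$ dividing $n$.
\begin{enumerate}
\item If $p^r\geq 3$ then $e_k(n;p)=p^r$ for every field $k$.
\item If $E/k$ is as in Theorem~\ref{T:fixed} then $e_k(E,n;p)=p^r-1$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $C$ have degree $n$. By Lemma~\ref{L:primary}, each primary component
away from $p$ has a divisor of degree coprime to $p$, and hence a closed
point of degree coprime to $p$. Splitting these components one after
another, we find an extension of degree coprime to $p$ over which $C$ has
degree $p^r$. The upper bounds now follow from
Propositions~\ref{P:upper} and~\ref{P:upper-fixed}.

Conversely, a curve of degree $p^r$ also has degree $n$. So the lower
bounds follow from Corollary~\ref{C:lower}(i), applied with $p^r$ in place
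of $n$. For (i) we use the curve \eqref{E:generic}, and note that
\eqref{E:plusone} still holds after any finite extension of $K$.
\end{proof}

\begin{Remark}
\label{R:CKM}
Let $X$ be the Severi--Brauer variety of a division algebra of degree $n$.
It is conjectured in \cite{CKM}, and proved there for $n=6$ in
characteristic $0$, that the image of every rational map
$X\dashrightarrow X$ has dimension at least $c(n)$. Suppose that this holds
for the cyclic algebra in Lemma~\ref{L:division}. Twisting would then give
the same bound for the equivariant self-maps of $\PP^{n-1}$, and
Proposition~\ref{P:key} would show that the upper bounds in
Theorems~\ref{T:main} and~\ref{T:fixed} are equalities. None of the results
above depends on this conjecture.
\end{Remark}

\section{Examples}
\label{S:examples}

\begin{Example}
Theorem~\ref{T:main} gives the following values, over any field $k$.
\[
\begin{array}{c|cccccccccccc}
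n & 3&4&5&6&7&8&9&10&11&12&13&14\\ \hline
e_k(n) & 3&4&5&4&7&8&9&6&11&5\text{ or }6&13&8
\end{array}
\]
For instance, let $\mathcal C\to B$ be a family of genus one curves over a
$k$-variety $B$. Suppose that every smooth intersection of two quadrics in
$\PP^3$, over every extension $K/k$, is isomorphic as an abstract curve to
the fibre above some point of $B(K)$. Then $\dim B\geq 4$.

The entries with $n=6,10,14$ exceed the values $3,5,7$ given by
Theorem~\ref{T:local} at the odd prime factor of $n$. The additional
parameter is the one found in Proposition~\ref{P:composite}.
\end{Example}

\begin{Example}
\label{E:37}
Let $E/\Q$ be the elliptic curve $y^2+y=x^3-x$. It has discriminant $37$,
and reduction type $\mathrm{I}_1$ at $37$. So Theorem~\ref{T:fixed} applies
for every $n\geq2$. In particular $e_\Q(E,n)=n-1$ for every prime power
$n$, including the powers of $37$.

On the other hand $e_\C(E,n)\leq 2$ for all $n$. Indeed, over $\C$ we have
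$E[n]\cong\mu_n^2$. If $K\supset\C$ then every class in $H^1(K,E)$ killed
by $n$ comes from a pair $(a_1,a_2)\in(K^\times/K^{\times n})^2$, and so
descends to $\C(a_1,a_2)$. Thus some hypothesis on $E$ is needed in
Theorem~\ref{T:fixed}.
\end{Example}

\end{document}
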